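# Every complex manifold is a leaf

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve the realization problem for leaves in the holomorphic category. Every connected complex manifold is biholomorphic to a leaf of a smooth foliation with complex leaves on a closed manifold. In each dimension, a single such foliation contains all Stein manifolds, and in particular one foliation contains all open Riemann surfaces. In codimension one the answer is negative: we exhibit Stein manifolds which are diffeomorphic to leaves but are not biholomorphic to any leaf.

## 0. Introduction

Let $(M,\mathcal F)$ be a closed manifold with a foliation by complex manifolds. This means that $\mathcal F$ is $C^\infty$ and that $T\mathcal F$ carries a smooth complex structure which is integrable along each leaf. We consider the following holomorphic form of Sondow's question [So].

**Problem.** *Which complex manifolds are biholomorphic to a leaf of such a foliation?*

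Up to diffeomorphism, every open surface is a leaf in codimension one [C-C2], and some manifolds of higher dimension are not [Gh], [I-N-T-T]. Up to quasi-isometry, there are obstructions in every codimension [A-H]. The closest result that we know on the problem itself follows from [A-B] and [Gre]: every Riemann surface is conformally a leaf of a compact lamination. The transversals of that lamination are not manifolds.

An example in codimension one will be useful. For $n\geq2$, put $q=z_0^3+z_1^2+\dots+z_n^2$. Divide
$$\{z\in\mathbb C^{n+1}\setminus\{0\}\ :\ q(z)\in\mathbb R\}$$
by $(z_0,z_1,\dots,z_n)\mapsto(4z_0,8z_1,\dots,8z_n)$. The levels of $q$ foliate the closed quotient, and the affine variety $V=\{q=1\}$ is a leaf. For $R$ large, the Stein manifold $V_R=V\cap\{|z|<R\}$ is diffeomorphic to $V$. We shall see that $V_R$ is a leaf too, but never in codimension one.

Our results are as follows. A leaf is *proper* if it is an embedded submanifold.

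**Theorem 1.** *Let $L$ be a connected complex manifold of dimension $n\geq1$. There is a foliation by complex manifolds of a closed manifold $M$ with a proper leaf biholomorphic to $L$. The dimension of $M$ depends only on $n$, and every leaf is biholomorphic to $L$ or to $\mathbb C^n$.*

**Theorem 2 (universality).** *For each $n\geq1$ there is one foliation by complex manifolds of a closed manifold with the following property: every connected open subset of every $n$-dimensional Stein manifold is biholomorphic to a proper leaf.*

Open Riemann surfaces are Stein, whence:

**Corollary 1.** *There is a foliation by Riemann surfaces of a closed manifold which has every open Riemann surface among its leaves.*

**Theorem 3 (codimension one).** *Let $L$ be a simply connected complex manifold, diffeomorphic to the interior of a compact manifold $K$. Assume that*

(i) *$\partial K$ is connected and has finite fundamental group;*

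(ii) *the natural map $H_c^*(L,\mathbb R)\to H^*(L,\mathbb R)$ is not zero.*

*If $L$ is biholomorphic to a leaf of a codimension-one foliation by complex manifolds of a closed manifold, then every bounded holomorphic function on $L$ is constant.*

**Corollary 2.** *Let $n\geq2$. Neither $V_R$ nor the blow-up of the unit ball of $\mathbb C^n$ at the origin is biholomorphic to a leaf of such a codimension-one foliation. Each of them is diffeomorphic to one.*

We do not know whether every open Riemann surface is biholomorphic to a leaf in codimension one. Our foliations use flat functions, and we make no claim in the real-analytic category.

The last section shows that compact surfaces cannot be included in Corollary 1.

The main tool for Theorems 1 and 2 is the absorption lemma of Section 3, a form of Reeb's turbulization. We magnify a leaf more and more towards its ends, so that it converges to its own tangent spaces. A contracting flow on a solvmanifold keeps this process inside a compact space.

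## 1. Differentiable preliminaries

All manifolds are Hausdorff and second countable.

Let $\lambda>1$ be the larger eigenvalue of $\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$. In a basis of eigenvectors, $\mathbb Z^2$ becomes a lattice $\Lambda\subset\mathbb R\times\mathbb R$. It is invariant under $(a,b)\mapsto(\lambda a,\lambda^{-1}b)$ and meets $\mathbb R\times\{0\}$ only at $0$.

Given $N$, let $P$ be the quotient of $\mathbb R^N\times\mathbb R^N\times\mathbb R$ by the translations in $\Lambda^N$ and by
$$(a,b,s)\longmapsto(\lambda a,\lambda^{-1}b,s+\log\lambda).$$
It is a closed manifold, a torus bundle over the circle. The vector fields
$$X_v=e^s\sum_i v_i\frac{\partial}{\partial a_i}\quad(v\in\mathbb R^N),\qquad S=\frac{\partial}{\partial s}$$
descend to $P$. So do the diffeomorphisms
$$T_{w,m}[a,b,s]=[a+e^sw,\ b,\ s+\log m]\qquad(w\in\mathbb R^N,\ m>0).$$
For each $p\in P$, the map $w\mapsto T_{w,1}(p)$ is an injective immersion, since $\Lambda$ meets $\mathbb R\times\{0\}$ trivially.

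**Lemma 1.** *Let $Z$ be a closed manifold, $\tau$ a vector bundle on $Z$ and $O\subset Z$ an open set. Let $\xi$ be a smooth section of $\operatorname{Hom}(\tau,TZ)$ over $O$. There is a smooth function $\mu>0$ on $O$ such that $\mu\xi$ and $d\mu\circ\xi$, extended by zero, are smooth on $Z$.*

*Proof.* Choose functions $\chi_k\geq0$ with compact support in $O$ whose positivity sets cover $O$. Choose $\varepsilon_k>0$ so that $\varepsilon_k\chi_k$, $\varepsilon_k\chi_k\xi$ and $\varepsilon_k\,d\chi_k\circ\xi$ have $C^k$-norm at most $2^{-k}$. The three series converge in $C^\infty(Z)$, and $\mu=\sum\varepsilon_k\chi_k$ works. $\square$

**Lemma 2.** *Let $g:U\to G$ be a submersion to a closed manifold. Assume that $TU$ is stably isomorphic to $g^*\kappa$ for some vector bundle $\kappa$ on $G$. Then there are a sphere bundle $Z\to G$ and an open embedding $U\times\mathbb R^j\to Z$ whose composition with the projection is $(u,y)\mapsto g(u)$. The dimension of $Z$ depends only on $\dim U$, $\dim G$ and the rank of $\kappa$.*

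*Proof.* Let $E$ be the sum of $\kappa$ and the normal bundle of an embedding of $G$ in $\mathbb R^{2\dim G+1}$. Since $\ker dg\oplus g^*TG\simeq TU$, the bundle $\ker dg$ is stably isomorphic to $g^*E$.

Take a proper embedding $\iota:U\to\mathbb R^k$ with $k=2\dim U+1$. Embed $U$ in the total space of $E\oplus\mathbb R^k$ by $u\mapsto(g(u),0,\iota(u))$. As $g$ is a submersion, the normal bundle can be identified with the orthogonal complement $\nu$ of $d\iota(\ker dg)$ in $g^*E\oplus\mathbb R^k$. This bundle is stably trivial and its rank exceeds $\dim U$, so it is trivial.

Addition in the fibres of $E\oplus\mathbb R^k$ maps a neighbourhood of the zero section of $\nu$ diffeomorphically onto a tubular neighbourhood of $U$, and it commutes with the projections to $G$. Take for $Z$ the fibrewise one-point compactification of $E\oplus\mathbb R^k$. $\square$

## 2. Families of non-compact complex manifolds

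We first put all the manifolds of Theorem 2 in one non-compact family. The coding by a real parameter imitates the universal open sets of descriptive set theory.

**Proposition 1.** *For each $n\geq1$ there are a manifold $U$ of dimension $2n+1$ and a submersion $U\to\mathbb R$ whose fibres form a foliation by complex manifolds, such that every connected open subset of an $n$-dimensional Stein manifold is biholomorphic to a fibre.*

We use two classical facts [Fo]. A Stein $n$-manifold embeds as a closed submanifold of $\mathbb C^{2n+1}$. Such a submanifold is a holomorphic retract of one of its neighbourhoods (Docquier–Grauert).

**Lemma 3.** *There is an $n$-dimensional complex manifold $Y$, with countably many components, in which every relatively compact open subset of every Stein $n$-manifold embeds holomorphically.*

*Proof.* Let $W\subset\mathbb C^{2n+1}$ be a finite union of balls with rational centres and radii. Consider the holomorphic maps $W\to\mathbb C^{2n+1}$ whose image lies in some closed $n$-dimensional complex submanifold. They form a separable space for the compact-open topology. Choose a countable dense subset, and one such submanifold for each of its elements. Let $Y$ be the disjoint union of all these submanifolds, as $W$ varies.

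Let $X\subset\mathbb C^{2n+1}$ be a closed $n$-dimensional submanifold, let $D\Subset X$ be open, and let $\rho$ be a holomorphic retraction onto $X$. Choose $W$ containing $\bar D$ and contained in the domain of $\rho$. Then $\rho|_W$ is a limit of chosen maps $\rho_i$. On $X\cap W$, these converge to the inclusion together with their derivatives. For large $i$, the map $\rho_i$ is therefore an injective immersion on $D$, and it embeds $D$ in $Y$. $\square$

Fix a countable base of $Y$ made of connected relatively compact open sets. Let $\mathcal D$ be the set of connected finite unions of its members.

For $D,D'\in\mathcal D$, consider the injective holomorphic maps $D\to D'$ which extend continuously to maps $\bar D\to D'$. They form a separable space for uniform convergence. Fix a countable dense subset $\mathcal E(D,D')$. A *chain* is a finite or infinite sequence
$$D_1\xrightarrow{\ \psi_1\ }D_2\xrightarrow{\ \psi_2\ }D_3\longrightarrow\cdots,\qquad\psi_j\in\mathcal E(D_j,D_{j+1}).$$
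Its direct limit is a connected complex manifold.

**Lemma 4.** *Every connected open subset $X$ of a Stein $n$-manifold is biholomorphic to the limit of an infinite chain.*

*Proof.* Give $X$ a complete Riemannian distance $d$, and exhaust it by connected open sets $X_1\Subset X_2\Subset\cdots$. Lemma 3 provides embeddings $\alpha_j:X_{j+1}\to Y$. Choose $D_j\in\mathcal D$ with
$$\alpha_j(\bar X_j)\subset D_j\Subset\alpha_j(X_{j+1}),$$
and put $\Omega_j=\alpha_j^{-1}(D_j)$. Choose $\psi_j\in\mathcal E(D_j,D_{j+1})$ so close to $\alpha_{j+1}\alpha_j^{-1}$ that the embedding
$$h_j=\alpha_{j+1}^{-1}\psi_j\alpha_j:\Omega_j\longrightarrow\Omega_{j+1}$$
moves points by at most $2^{-j}$.

The maps $h_k\circ\dots\circ h_j$ converge uniformly, as $k\to\infty$, to a holomorphic map $g_j:\Omega_j\to X$. We have
$$g_{j+1}\circ h_j=g_j,\qquad d(g_j(x),x)\leq2^{1-j}.$$
So the $g_j$ define a holomorphic map $g$ from the limit of the chain to $X$.

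The $g_k$ tend to the identity on compact sets, hence in the $C^1$ sense. Thus, given a compact set $C\subset X$, for large $k$ the map $g_k$ is injective on $C$ and its image contains $C$. The second property shows that $g$ is onto.

For fixed $j$, the sets $h_{k-1}\circ\dots\circ h_j(\Omega_j)$ all lie in the closed $1$-neighbourhood of $\bar\Omega_j$, which is compact. Hence $g_j=g_k\circ h_{k-1}\circ\dots\circ h_j$ is injective. So $g$ is bijective, and it is a biholomorphism. $\square$

*Proof of Proposition 1.* There are countably many finite chains $w$. Let $D_w$ be the last term of $w$. Choose non-empty bounded open intervals $I_w$ such that:

(i) the chains of length one have pairwise disjoint intervals;

(ii) the one-step extensions of $w$ have pairwise disjoint intervals, with closures in $I_w$.

If $w'$ extends $w$ by the map $\psi$, identify $(x,y)\in D_w\times I_{w'}$ with $(\psi(x),y)\in D_{w'}\times I_{w'}$. Let $U$ be the space obtained from the $D_w\times I_w$ by these identifications.

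For given $y$, the chains $w$ with $y\in I_w$ are totally ordered by extension. So each $D_w\times I_w$ embeds as an open subset of $U$, and two points with the same $y$ lie in one of these subsets. Points with different $y$ are separated by the function $y$. Hence $U$ is Hausdorff.

The fibres of $y$ are limits of chains, and they form a foliation by complex manifolds. By (ii), the intervals along any infinite chain have a common point. The fibre over that point is the limit of the chain. Lemma 4 concludes the proof. $\square$

## 3. Foliations by complex manifolds and the absorption lemma

If $(U,\mathcal G)$ is foliated by complex manifolds and $Q$ is a manifold, we foliate $U\times Q$ by the products of a leaf and a point. A *CR-isomorphism* is a diffeomorphism which sends leaves biholomorphically to leaves.

**Absorption lemma.** *Let $\mathcal G$ be a foliation by complex manifolds of dimension $n\geq1$ on a manifold $U$, not necessarily compact. There is a foliation $\mathcal F$ by complex manifolds of a closed manifold $M$ such that:*

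(i) *a saturated open subset of $M$ is CR-isomorphic to $U\times Q$, for some non-empty manifold $Q$;*

(ii) *all the other leaves are biholomorphic to $\mathbb C^n$.*

*The dimension of $M$ depends only on $n$ and $\dim U$.*

We begin with a special case.

**Lemma 5.** *Let $Z$ be a closed manifold. Let $\tau\subset Z\times\mathbb R^N$ be a subbundle of real rank $2n$, equipped with a complex structure. Let $O\subset Z$ be an open set with a foliation $\mathcal G$ by complex manifolds. Assume that there is a smooth map $f:O\to\mathbb R^N$ such that $df$ restricts to a complex linear isomorphism $T_z\mathcal G\to\tau_z$ for every $z\in O$.*

*Then $P\times Z$ has a foliation by complex manifolds for which $P\times O$ is saturated and CR-isomorphic to the product of $P$ and $(O,\mathcal G)$. The other leaves are biholomorphic to $\mathbb C^n$.*

*Proof.* Let $\xi:\tau|_O\to T\mathcal G$ be the inverse of $df$, and let $\mu$ be given by Lemma 1. For $(p,z)\in P\times Z$ and $v\in\tau_z$, set
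$$H(v)=\big(X_v+d\mu(\xi v)\,S,\ \ \mu\,\xi v\big)\in T_pP\oplus T_zZ.$$
The terms containing $\mu$ are understood to vanish outside $O$. By Lemma 1, $H$ is a smooth bundle map. It is injective, because $X_v$ and $S$ are independent for $v\neq0$. Its image $\mathcal H$ is thus a smooth subbundle of $T(P\times Z)$. We give $\mathcal H$ the complex structure transported from $\tau$.

Consider the diffeomorphism
$$\Phi:P\times O\longrightarrow P\times O,\qquad\Phi(p,z)=\big(T_{f(z),\mu(z)}(p),\,z\big).$$
Let $p=[a,b,s]$, and apply $d\Phi$ to the vector $(0,\mu\,\xi v)$ at $(p,z)$. The $a$-component of the result is $e^s\mu v=e^{s+\log\mu}v$, which is $X_v$ at the image point. The $b$-component is zero, and the $s$-component is $d\mu(\xi v)$. Therefore
$$d\Phi(0,\mu\,\xi v)=H(v).$$
Since $v\mapsto\mu\,\xi v$ is complex linear, $\Phi$ sends each product of a point and a leaf of $\mathcal G$ biholomorphically onto an integral manifold of $\mathcal H$.

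If $z\notin O$, then $H(v)=(X_v,0)$. The map
$$w\in\tau_z\longmapsto(T_{w,1}(p),z)$$
is then an injective holomorphic parametrization of an integral manifold by $\tau_z\simeq\mathbb C^n$.

These connected integral manifolds form a partition of $P\times Z$. Hence $\mathcal H$ is integrable, they are its leaves, and the complex structure is integrable on each of them. $\square$

*Proof of the absorption lemma.* Put $d=\dim U$. Choose a Riemannian metric on $U$ for which the complex structure of $T\mathcal G$ is orthogonal. By Nash's theorem ([Na]; see also [Gro]), there is a smooth isometric immersion $e:U\to\mathbb R^N$, where $N>d$ depends only on $d$.

Let $G$ be the space of triples $(\tau,J,\kappa)$, where $\tau\subset\kappa\subset\mathbb R^N$ are subspaces of dimensions $2n$ and $d$, and $J$ is an orthogonal complex structure on $\tau$. It is a closed manifold, on which $SO(N)$ acts transitively. We also write $\tau$ and $\kappa$ for the tautological bundles on $G$.

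Taking the images under $de$ of $T\mathcal G$, of its complex structure and of $TU$ defines a Gauss map $g_0:U\to G$. By transitivity,
$$g:U\times SO(N)\longrightarrow G,\qquad g(x,r)=r\cdot g_0(x)$$
is a submersion. The bundle $g^*\kappa$ is isomorphic to the pull-back of $TU$, and $SO(N)$ is parallelizable. So Lemma 2 applies. It identifies
$$O=U\times SO(N)\times\mathbb R^j$$
with an open subset of a closed manifold $Z$ fibred over $G$, in such a way that the projection of $(x,r,y)$ is $g(x,r)$.

Pull $(\tau,J)$ back to $Z$, give $O$ the product foliation, and put $f(x,r,y)=r\,e(x)$. By the definition of $g$, the differential of $f$ maps the tangent space of the foliation onto $\tau$, complex linearly and isomorphically. Lemma 5 gives the result, with $M=P\times Z$ and $Q=P\times SO(N)\times\mathbb R^j$. $\square$

## 4. Proof of Theorems 1 and 2

For Theorem 1, apply the absorption lemma to $U=L$, foliated by a single leaf. The leaves $L\times\{\text{point}\}$ are embedded in an open subset of $M$, so they are proper. All the others are copies of $\mathbb C^n$.

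For Theorem 2, apply it to the family of Proposition 1. The fibres of that family are embedded in $U$, so they again give proper leaves. $\square$

**Remark.** For a single open Riemann surface $\Sigma$, the construction is much smaller. There is a holomorphic immersion $f:\Sigma\to\mathbb C$ [G-N]. By the classification of open surfaces [Ri], $\Sigma$ embeds in $S^3$, and it has a tubular neighbourhood $O\simeq\Sigma\times\mathbb R$. Lemma 5, with $\tau=S^3\times\mathbb C$, realizes $\Sigma$ in the $8$-manifold $P\times S^3$.

## 5. Proof of Theorem 3

We show that $L$ spirals onto a compact leaf, and then examine its holomorphic functions along the spiral.

The first part adapts Ghys's argument [Gh], with the intersection form playing the role it has in [M-S]. It includes the cases we need of Dippolito's stability theorem [Di] and of the generalized Kopell lemma of Cantwell and Conlon [C-C1], and we prove both. In the second part we compare the complex structure of a spiralling end with that of the cyclic covering of the compact leaf, a technique used in [M-V] and [M-N-V].

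We may assume that $M$ is connected. Since $L$ is simply connected, we may also pass to a double covering and assume that $\mathcal F$ is transversely oriented. Fix a Riemannian metric on $M$ and the flow $\varphi_t$ of a transverse vector field. The leaves are complete and have uniformly bounded geometry.

### Gaps

Let $W$ be a saturated open set. We say that a leaf $F\not\subset W$ *borders* $W$ if, for one and hence every $x\in F$, the point $\varphi_t(x)$ lies in $W$ for all small $t>0$. The *gap* at $x$ is the maximal arc
$$I_x=\{\varphi_t(x):0<t<\ell(x)\}\subset W,$$
parametrized by $t$. Distinct points of $F$ have disjoint gaps.

By compactness of $M$, there are constants $\varepsilon,C>0$ with the following property. The holonomy $h$ along a leafwise path of length at most $1$ is defined on the orbit segment $|t|\leq\varepsilon$, and satisfies
$$C^{-1}\leq h'\leq C,\qquad|(\log h')'|\leq C.$$
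Holonomy preserves $W$. So it sends gaps shorter than $\varepsilon$ onto gaps, and $\min(\ell,\varepsilon)$ varies by a bounded factor on unit balls of $F$.

The gaps are disjoint and $M$ has finite volume, so $\int_F\min(\ell,\varepsilon)<\infty$. It follows that $\ell$ tends to $0$ at infinity in $F$, and that
$$\sum_v\min(\ell(v),\varepsilon)<\infty\tag{1}$$
when $v$ ranges over a uniformly separated subset of $F$. Outside a compact subset of $F$, the gaps thus form a foliated interval bundle, and loops act on whole gaps.

Taking $\varepsilon$ small, we may assume that every local section of the gaps which is tangent to $\mathcal F$ and has height less than $\varepsilon$ is locally $2$-bi-Lipschitz onto its image. We shall use the following observation.

$(\dagger)$ *Let $B$ be a complete manifold of bounded geometry with compact, possibly empty, boundary. An injective, locally $2$-bi-Lipschitz, codimension-zero immersion of $B$ in a leaf is proper.*

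Indeed, disjoint balls of a fixed radius far from $\partial B$ have disjoint images containing balls of a fixed radius. Only finitely many of these can have their centres in a given compact subset of the leaf.

**Lemma 6.** *Let $F$ border $W$. Assume that its germinal holonomy on that side is trivial, and that the loops outside some compact subset of $F$ act trivially on the gaps. Then, for $x\in F$ and small $t>0$, the leaf through $\varphi_t(x)$ is diffeomorphic to $F$.*

*Proof.* Take a large compact connected domain $F_0\subset F$ with smooth boundary, containing $x$. The group $\pi_1(F_0)$ is finitely generated, and $\partial F_0$ has finitely many components.

As the germinal holonomy is trivial, for small $t$ there is a section of the gaps over $F_0$ which passes through $\varphi_t(x)$ and is tangent to $\mathcal F$. For the same reason, if $t$ is small enough, its values on the boundary of each component $B$ of $F\setminus F_0$ correspond under holonomy along $\bar B$. It therefore extends over every $B$.

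We obtain an injective local diffeomorphism from $F$ to a leaf. By $(\dagger)$ it is proper, hence onto. $\square$

### Step 1. The leaves diffeomorphic to $L$

We first note that

$(*)$ *$L$ does not contain two disjoint copies of $K$.*

By Poincaré duality and hypothesis (ii), the pairing $\int a\wedge b$ on $H_c^*(L,\mathbb R)$ has finite rank $r>0$. Two disjoint copies of $K$ would give two orthogonal subspaces, on each of which the pairing has rank $r$. This is impossible.

Let $\Omega$ be the union of the leaves diffeomorphic to $L$, and let $F$ be one of them. Choose a copy of $K$ in $F$ whose complement is $\partial K\times(0,\infty)$. As $K$ is simply connected, it has a product neighbourhood $K\times(-\delta,\delta)$ whose slices lie in leaves. By $(*)$, each leaf of $\Omega$ contains at most one slice.

In particular, $F$ is proper and borders $M\setminus\bar F$ on both sides. Its germinal holonomy is trivial. The loops near its end act trivially on the gaps, because $\pi_1(\partial K)$ is finite and an increasing homeomorphism of finite order of an interval is the identity. By Lemma 6, $\Omega$ is open.

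Let $W$ be the component of $\Omega$ containing $L$. For small $\delta$, the intervals $(-\delta,\delta)$ above are charts for the space of leaves of $W$. This space is Hausdorff: two distinct leaves have disjoint neighbourhoods $K\times(-\delta,\delta)$, and by $(*)$ no leaf of $W$ meets both. So it is $\mathbb R$ or $\mathbb R/\mathbb Z$. Let $\theta$ be the projection of $W$ onto it.

The leaf $L$ is closed in $W$ and is not compact, so $W\neq M$. After reversing the flow if necessary, some leaf $F$ borders $W$. This leaf is not diffeomorphic to $L$, for otherwise it would lie in $W$.

On each gap, $\theta$ lifts to a strictly monotone real function $\tilde\theta$, which we may take to be increasing. The holonomy $h_c$ of a loop $c$ in $F$ satisfies
$$\tilde\theta\circ h_c=\tilde\theta+\nu(c),\tag{2}$$
where $\nu:\pi_1(F)\to\mathbb Z$ is a homomorphism. If the space of leaves is $\mathbb R$, then $\nu=0$.

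If $\nu$ were zero, all these holonomies would be trivial, and Lemma 6 would make $F$ diffeomorphic to $L$. Hence $\nu\neq0$, and the space of leaves is the circle. By (2), $\tilde\theta\to-\infty$ as $t\to0$. Consequently $L$ meets every gap infinitely often.

### Step 2. The homomorphism $\nu$ vanishes on loops outside a compact set

Fix $\rho>0$, small compared with $1$ and with the injectivity radius of the leaves. Take a maximal $\rho$-separated subset of $F$, and join points at distance at most $3\rho$ by geodesics. This gives a connected, locally finite graph. Every loop of $F$ is freely homotopic to a nearby edge loop.

Remove finitely many vertices, so that $\ell<\varepsilon$ along the remaining edges. Finitely many components remain. If the assertion is false, one of them contains simple cycles $c_k$ which leave every finite set and satisfy $\nu(c_k)\neq0$. Fix a vertex $v_0$ of that component and a vertex $v_k$ of $c_k$.

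For the holonomy $h$ between gaps along an edge path, the oscillation of $\log h'$ is at most $C\sum\ell(v)$, where the sum runs over the vertices of the path. Let $g_k$ be the holonomy of $c_k$ on $I_{v_k}$. Its derivative equals $1$ somewhere. So, by (1), $g_k'\to1$ uniformly, and $g_k$ moves points by $o(\ell(v_k))$.

Let $a_k:I_{v_0}\to I_{v_k}$ be the holonomy along a simple path in the component. By (1) again, $a_k'$ is within a fixed factor of $\ell(v_k)/\ell(v_0)$. Therefore $a_k^{-1}g_ka_k$ tends uniformly to the identity of $I_{v_0}$. But by (2), this map changes $\tilde\theta$ by a non-zero integer. This contradicts the continuity of $\tilde\theta$.

### Step 3. The leaf $F$ is compact

Suppose not. Let $B$ be the closure of an unbounded component of the complement of a large compact domain in $F$. By Step 2 and (2), the loops of $B$ act trivially on the gaps.

Two points of $L$ in one gap over $B$ thus extend to two disjoint sections $B\to L$. By $(\dagger)$, their images are closed non-compact domains of $L$ with compact boundaries. Then $L$ has at least two ends, whereas $\partial K$ is connected.

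### Step 4. Bounded holomorphic functions

Let $\tilde F\to F$ be the infinite cyclic covering defined by $\ker\nu$. Write $x\in F$ for the image of $\tilde x\in\tilde F$. For small $t>0$, the map $(x,t)\mapsto\theta(\varphi_t(x))$ lifts to a real function $\Theta(\tilde x,t)$. We can choose a generator $\gamma$ of the deck group so that
$$\Theta(\gamma\tilde x,t)=\Theta(\tilde x,t)+m$$
with $m$ a positive integer. Choose a smooth proper function $u:\tilde F\to\mathbb R$ with $u\circ\gamma=u+1$.

Write $L=\theta^{-1}(c\bmod\mathbb Z)$. The function $\Theta$ increases with $t$ and tends to $-\infty$ as $t\to0$, uniformly on compact subsets of $\tilde F$. So the equation $\Theta(\tilde x,t)=c$ has a unique small solution $t(\tilde x)$ on $\{u\geq u_0\}$, for a large regular value $u_0$. Moreover $t(\tilde x)\to0$ as $u\to\infty$. The map
$$\sigma:\{u\geq u_0\}\longrightarrow L,\qquad\sigma(\tilde x)=\varphi_{t(\tilde x)}(x)$$
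is injective, because gaps are disjoint and $m\neq0$. By $(\dagger)$ it is proper. As $L$ has only one end, the compact hypersurfaces
$$N_k=\sigma(\{u=u_0+k\})$$
bound compact domains which exhaust $L$.

Let $h$ be a bounded holomorphic function on $L$. The maps $\sigma\circ\gamma^k$ take their values in $L$ and converge, uniformly on compact sets, to the covering map $\tilde F\to F\subset M$. By Nirenberg's theorem [Ni], $\mathcal F$ has charts in $\mathbb C^n\times\mathbb R$ which are holomorphic on the plaques. Apply Montel's theorem in these charts. It shows that every subsequence of $h\circ\sigma\circ\gamma^k$ has a further subsequence converging locally uniformly to a bounded holomorphic function $h_\infty$ on $\tilde F$.

Such a function is constant. This is a case of a theorem of Lin [Li], and we recall the argument. Put $A=\sup|h_\infty\circ\gamma-h_\infty|$. Since $F$ is compact, some limit $h^*$ of translates of $h_\infty$ is such that $|h^*\circ\gamma-h^*|$ attains a maximum equal to $A$. Then $h^*\circ\gamma-h^*$ is constant. This constant is zero, since $h^*$ is bounded. So $A=0$, and $h_\infty$ descends to the compact manifold $F$.

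It follows that the oscillation of $h$ on $N_k$ tends to $0$. By the maximum principle, so does its oscillation on the domain bounded by $N_k$. Hence $h$ is constant. $\square$

*Proof of Corollary 2.* The manifold $V_R$ is diffeomorphic to the Milnor fibre of the singularity $q=0$, of type $A_2$. It is simply connected, and its intersection form is not zero. Its boundary is the link of the singularity, whose fundamental group has order $3$ for $n=2$ and is trivial for $n\geq3$ [Mi].

The blown-up ball is an open disc bundle over $\mathbb P^{n-1}$ with boundary $S^{2n-1}$. The class of its exceptional divisor has compact support and is non-zero in $H^2$.

Both manifolds carry non-constant bounded holomorphic functions, so Theorem 3 excludes them.

The first is diffeomorphic to the leaf $V$ of the introduction. For the second, foliate $(\mathbb C^n\times\mathbb R)\setminus\{0\}$ by the levels of the last coordinate, blow up the origin in each non-zero level, and divide by the homothety of ratio $2$. The non-compact leaves are blow-ups of $\mathbb C^n$ at one point, and they are diffeomorphic to the blown-up ball. $\square$

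## 6. Open leaves versus compact leaves

Theorem 1 realizes complex manifolds one at a time, while Theorem 2 realizes a whole class at once. Already for Riemann surfaces, no foliation realizes them all.

**Proposition 2.** *Let $\mathcal F$ be a foliation of codimension $k$ by Riemann surfaces. If $6g-6>k$ and $g\geq2$, then some compact Riemann surface of genus $g$ is not biholomorphic to a leaf.*

*Proof.* Fix a closed oriented surface $\Sigma$ of genus $g$. Consider the embeddings of $\Sigma$ which are orientation-preserving diffeomorphisms onto leaves. They form a second countable space for the $C^1$ topology, and each defines a point of Teichmüller space.

Fix one of them, and a small closed tubular neighbourhood of its image, fibred over $\Sigma$ by discs transverse to $\mathcal F$. The images of nearby embeddings are sections of this fibration. Along any path in $\Sigma$, these sections solve the same differential equation. By Gronwall's inequality, the uniform distance between two of them is bounded by a constant times their distance $\delta$ in one fixed fibre.

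The leafwise complex structure is smooth. So the identity of $\Sigma$ is $(1+O(\delta))$-quasiconformal between the two induced structures. The corresponding points of Teichmüller space therefore form a Lipschitz image of a subset of a $k$-dimensional disc.

Countably many such sets contain all the marked leaves of genus $g$. Their union has Hausdorff dimension at most $k$, whereas Teichmüller space has dimension $6g-6$. $\square$

The difference with Corollary 1 comes from Lemmas 3 and 4. An open Riemann surface can be assembled from a countable stock of pieces, so a single real parameter suffices to list them all.
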